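\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.25cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\vr}{\varrho}
\newcommand{\pa}{\partial}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sd}{\mathsf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step #1 (#2).}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
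\title{A sharp compactness criterion for the fractional Yamabe problem\\ of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X^{n+1},g^+)$ be a Poincar\'e--Einstein manifold with conformal infinity $(M^n,[\hat h])$, and let $P^\ga$ be its fractional conformal Laplacian, where $0<\ga<n/2$ and neither $\ga$ nor $n/2-\ga$ is an integer. We show that compactness for
\[P^\ga u=u^{\frac{n+2\ga}{n-2\ga}},\quad u>0\quad\text{on }M\]
is governed by two explicit finite matrices that depend only on $n$ and $\ga$. If both are positive definite and the Green's function is positive, the maxima of solutions can blow up only where the Weyl tensor vanishes to high order and the mass is nonpositive. If one has a negative eigenvalue, there is a Poincar\'e--Einstein metric on the ball, with positive Green's function, whose solutions blow up at a point of positive mass. In every large dimension the two regimes are separated by a single transition exponent $\ga_n^*$, and $n-2\ga_n^*$ tends to approximately $16.2$.
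\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
Given $n\ge3$, let $(X^{n+1},g^+)$ be a Poincar\'e--Einstein manifold, that is, a conformally compact manifold with $\mathrm{Ric}=-ng^+$. We assume that its conformal infinity $(M^n,[\hat h])$ is smooth and connected. For $\ga\in(0,n/2)$, scattering theory provides a self-adjoint elliptic pseudodifferential operator $P^\ga_{\hat h}$ on $M$ with principal symbol $|\xi|^{2\ga}$ \cite{GZ,JS,CG}. It satisfies
\[P^\ga_{v^{4/(n-2\ga)}\hat h}=v^{-\frac{n+2\ga}{n-2\ga}}P^\ga_{\hat h}(v\,\cdot).\]
For integer $\ga$ it is the GJMS operator. The metrics in $[\hat h]$ of constant positive fractional curvature correspond, up to scale, to the solutions of
\begin{equation}\label{eq-main}
P^\ga_{\hat h}u=u^{\frac{n+2\ga}{n-2\ga}},\quad u>0\quad\text{on }M.
\end{equation}

For $\ga=1$ this is the Yamabe equation, and Schoen conjectured that its solutions form a compact set unless $M$ is the round sphere. Khuri, Marques and Schoen \cite{KMS} proved this for $n\le24$, given the positive mass theorem. Brendle \cite{Br} and Brendle--Marques \cite{BM} disproved it for $n\ge25$.

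For $\ga=2$, Wei and Zhao \cite{WZ} found counterexamples when $n\ge25$. Mazumdar and Premoselli \cite{MP} obtained compactness results at every integer order. Gong, Kim and Wei \cite{GKW0,GKW1,GKW2} then determined the critical dimension for every integer $\ga$, assuming positivity of the Green's function and of the mass. It equals $24$, $24$, $26$ for $\ga=1,2,3$, and $2\ga+16$ for $\ga\ge18$.

Much less is available when the operator is nonlocal. Kim, Musso and Wei \cite{KMW} constructed non-compact examples for $\ga\in(0,1)$ and $n\ge25$, and also for $n=24$ if $\ga<0.940\ldots$. Their work raises the question of how the critical dimension depends on $\ga$. Their fillings have constant scalar curvature but are not required to be Einstein, as in Almaraz's examples \cite{Al} for $\ga=1/2$. For such fillings the interior geometry can cause blow-up by itself: for the scalar-flat boundary Yamabe problem this already happens at $n=14$ \cite{GKMW}. Compactness has been proved for certain locally conformally flat manifolds \cite{QR}, and for $\ga\in(0,1)$ and non-umbilic boundaries \cite{KMW2}. The latter never occur for Einstein fillings.

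\medskip
We answer the question for Einstein fillings, in both directions and over the whole range of orders. Put
\[\nu=\frac n2,\qquad \si=\nu-\ga,\qquad s=\nu+\ga,\qquad p=\frac s\si,\qquad c=\frac{\nu^2-\ga^2}{n-1}.\]
\emph{Throughout, $\ga$ and $\si$ are not integers.} For integers $2\le L<\si$ define
\begin{equation}\label{eq-mu}
\mu_L=\frac{(L!)^2(L-1)!\,(\nu)_L}{\prod_{i=2}^L\big((\nu-i)^2-\ga^2\big)}\sum_{i=1}^L\binom{\nu-1}{L-i}\frac{c+\frac{\nu-i}{2i-1}}{(2i+1)\,(i-1)!\,(\nu-2)^{\underline{i-1}}}\prod_{m=1}^{i-1}(m^2-\ga^2).
\end{equation}
Let $\zeta_i=i(i+n)$ and $N_L(\zeta)=\prod_{i=2}^{L-1}(\zeta-\zeta_i)$. Let $\Lambda$ be the linear functional on polynomials of degree less than $\si-2$ with $\Lambda(N_L)=\mu_L$. For a real polynomial $q$, the symmetric expression $q(y)q(y')$ becomes a polynomial $q^\sharp(\zeta)$ under the substitution
\[y+y'=2\zeta+n,\qquad yy'=\zeta(\zeta+n-1).\]
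We obtain two quadratic forms,
\[\fB_\ell(q)=\Lambda(N_\ell\,q^\sharp)\qquad\text{on }\{q:\ \ell+2\deg q<\si\},\qquad \ell=2,3.\]
A form on the zero space counts as positive definite.

We use the usual hypothesis on the operator (see \cite{GQ,CC} for sufficient conditions when $\ga<2$):
\begin{itemize}
\item[(G)] $\nu^2-\ga^2$ is not an eigenvalue of $-\Delta_{g^+}$, the operator $P^\ga$ is invertible, and its Green's function $G$ is positive.
\end{itemize}
In conformal normal coordinates of high order at $x_0\in M$ \cite{LP}, slightly adjusted to have determinant one, the metric is $e^h$ with
\[\tr h=0,\qquad h=O(|x|^2),\qquad h(x)x=O(|x|^{2n}).\]
Let $\cZ$ be the set of points at which $h=o(|x|^\si)$. At such a point the Weyl tensor satisfies $\nabla^jW=0$ for all $j<\si-2$. The \emph{mass} at $x_0\in\cZ$ is
\[\fm(x_0)=\lim_{\vr\to0}\Big(\mathop{\rm mean}_{|x|=\vr}G(x,0)-c_0\vr^{-2\si}\Big),\]
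where $G_0(x,y)=c_0|x-y|^{-2\si}$ is the Green's function of $(-\Delta)^\ga$. The limit exists by Lemma \ref{lem-mass}.

Our results are the following.

\begin{thm}\label{thm-cpt}
Suppose that $\fB_2$ and $\fB_3$ are positive definite and that $(X,g^+)$ satisfies {\rm(G)}. If $u_i$ solve \eqref{eq-main} and $\max u_i\to\infty$, then every limit $x_0$ of their maximum points lies in $\cZ$ and has $\fm(x_0)\le0$. Consequently, if $\fm>0$ on $\cZ$, and in particular if $\cZ$ is empty, the solution set is compact in $C^\infty(M)$.
\end{thm}

\begin{thm}\label{thm-non}
Suppose that $\fB_2$ or $\fB_3$ takes a negative value. Then there is a Poincar\'e--Einstein metric on the ball, with smooth conformal infinity and satisfying {\rm(G)}, for which \eqref{eq-main} has solutions $u_i$ with $\max u_i\to\infty$. Their maximum points converge to a point $x_0\in\cZ$ with $\fm(x_0)>0$.
\end{thm}

\begin{thm}\label{thm-large}
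For every sufficiently large $n$ there is a number $\ga_n^*$ such that both forms are positive definite when $\ga>\ga_n^*$, while $\fB_2$ takes a negative value when $\ga<\ga_n^*$. Moreover, $n-2\ga_n^*$ converges to a number $a_*\in(16.2,\,16.22)$.
\end{thm}

\begin{rmk}
1. For any given $n$ and $\ga$, the hypotheses on $\fB_2$ and $\fB_3$ are decided by a finite computation with \eqref{eq-mu}. Both forms are always positive definite for $n<2\ga+8$ (Lemma \ref{lem-pos}).

2. Formula \eqref{eq-mu} also makes sense at integer $\ga$, which gives checks that we do not use. At $\ga=1$, the restriction of $\fB_2$ to linear $q$ becomes indefinite between $n=51$ and $n=52$, as in \cite{Br}. At $\ga=2$ and $n=25$, a negative direction requires a quartic $q$, as in \cite{WZ}. Numerically, $a_*$ agrees with the constant $16.2018\ldots$ found for integer orders in \cite{GKW1}.

3. We do not treat integer $\si$, or the borderline case in which a form is semidefinite and singular. As in \cite{GKW2}, positivity of the Green's function and of the mass are hypotheses. In Theorem \ref{thm-non} the sign of the mass is established only at the blow-up point. The lower bound on $n$ in Theorem \ref{thm-large} is not made explicit.
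\end{rmk}

The closest works are \cite{GKW1,GKW2}. From them we take the idea of expressing the Pohozaev form of \cite{KMS} through the Hessian on transverse-traceless (TT) tensors and splitting it into scalar, vector and tensor sectors. For invariant Hessians on spheres see also \cite{MO}. Their Hessian is a polynomial of degree $\ga$ in the Lichnerowicz Laplacian, and positivity is verified by computer for 218 families of matrices. Here the Hessian is nonlocal. We compute it in hyperbolic space for $\ga<1$, continue it analytically in $\ga$, and reduce every sector to $\fB_2$ and $\fB_3$ by an exact identity. The Fourier computation comes from \cite{GQ,KMW}, and the coefficient of the Weyl tensor itself was studied in \cite{GW}. The blow-up analysis uses the integral formulation of \cite{JLX} and a radius of influence as in \cite{DH}. The examples follow the gluing scheme of \cite{Br}.

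\medskip\noindent\textbf{Structure of this paper.}
Section \ref{sec-set} compares the Green's function with those of small perturbations of hyperbolic space; the estimates are proved in Appendix \ref{app-A}. Section \ref{sec-red} derives the balancing condition satisfied by a concentrating solution. Section \ref{sec-exp} and Appendix \ref{app-B} identify its quadratic part with $\fB_2$ and $\fB_3$. The three theorems are proved in Sections \ref{sec-cpt}--\ref{sec-large}. For compactness it suffices to examine the highest bubble. For non-compactness we fix the bubbles and adjust the metric, which avoids computing any Hessian in the center of the bubble.

\bigskip\noindent\textbf{Notation.}

\smallskip\noindent- $(a)_m$ and $a^{\underline m}$ are the rising and falling factorials.

\smallskip\noindent- Points of the upper half-space are $z=(x,\rho)$. Its hyperbolic metric is $g_0=\rho^{-2}|dz|^2$, with distance $\sd$ and base point $o=(0,1)$. We identify $\R^n\cup\{\infty\}$ with $S^n$.

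\smallskip\noindent- $B_r\subset\R^n$ is a ball about $0$, $\|\cdot\|$ is the norm of $L^{p+1}(\R^n)$, and $\ip\cdot\cdot$ is the integral pairing.

\smallskip\noindent- $\chi$ is a radial cutoff equal to $1$ on $|z|\le1$ and to $0$ on $|z|\ge2$, and $\chi_R=\chi(\cdot/R)$.

\smallskip\noindent- We fix $\delta$ with $\max\{n-1,2\ga,2\si\}<\delta<n$. We put $d=\max\{1,\lfloor\si\rfloor\}$ and $2\varepsilon_0=\min\{2d+2,\delta\}-2\si>0$.

\section{Setting of the problem}\label{sec-set}
\subsection{Model metrics}
In geodesic normal coordinates for a representative $e^h$, a Poincar\'e--Einstein metric has the form \cite{FG,C+}
\begin{equation}\label{eq-FG}
g^+=\rho^{-2}\big(d\rho^2+e^{k[h]}\big)+\fr,\qquad k[h]=h+\sum_{0<2j<n}\rho^{2j}k_j[h],\qquad |\fr|_{g_0}=O(\rho^\delta).
\end{equation}
The bound on $\fr$ is preserved by $\rho\pa$-derivatives. Each $k_j[h]$ is a universal holomorphic function of a finite jet of $h$. The map $h\mapsto k[h]$ vanishes at $0$ and commutes with Euclidean motions and dilations.

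\begin{dfn}
Fix $l$ large and $\eta>0$ small. A \emph{model metric} is a tensor $g=g_0e^k+\fr$, possibly complex, such that:
\begin{itemize}
\item[-] $k$ is a $C^l$ field of symmetric endomorphisms on $\R^{n+1}\cup\{\infty\}$, invariant under $\rho\mapsto-\rho$, whose value on $\{\rho=0\}$ is $h\oplus0$ with $\tr h=0$;
\item[-] $\big(\rho/(1+|z|^2)\big)^{-\delta}\fr$ is bounded in the H\"older space $C^{2,1/2}$ of $g_0$;
\item[-] the sum $\|g\|_*$ of these two norms is less than $\eta$.
\end{itemize}
\end{dfn}

\begin{prop}\label{prop-G}
1. Each model metric $g$ has a symmetric kernel $G_g$ with $|G_g-G_0|\le C\|g\|_*G_0$. It is holomorphic in $(k,\fr)$ and equivariant under M\"obius maps. If $g$ is Poincar\'e--Einstein, then {\rm(G)} holds and $G_g$ is the Green's function.

2. Let $g'$ be a second model metric, or a manifold satisfying {\rm(G)}, that coincides with $g$ on $\{|z|\le1\}$. Then $G_g-G_{g'}$ is bounded in a H\"older norm on $B_{1/2}\times B_{1/2}$. The bound is uniform over model metrics, and over compact families of charts of a fixed manifold.

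For model metrics these statements hold locally uniformly, and holomorphically, for non-integer $\ga$ in a complex neighborhood of $(0,\nu)$.
\end{prop}

The proof is given in Appendix \ref{app-A}.

\begin{prop}[\cite{GL,Le,Bi,C+}]\label{prop-GL}
Let $h$ be a smooth trace-free tensor on $S^n$, small in $C^{l+n}$. There is a Poincar\'e--Einstein model metric $g[h]$ whose conformal infinity is the class of $e^h$. It depends analytically on $h$ and is locally unique up to diffeomorphisms. If $h$ is supported in $B_4$, we may take $k=k[h]$ on $\{|z|\le8\}$.
\end{prop}

Indeed, the truncated expansion, cut off away from the boundary, is Einstein up to $O(\rho^n)$. The gauged Einstein operator has linearization $\frac12(\Delta_L+2n)$ at $g_0$, which is invertible at weight $\delta$ by \cite[Theorem C and Proposition D]{Le}. The implicit function theorem then gives $\fr$, and the resulting metric is Einstein by \cite[Lemma 2.2]{GL}. Local uniqueness is in \cite{Bi} and boundary regularity in \cite{C+}.

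\subsection{Bubbles and the dyadic decomposition}
Let $w=c_{n,\ga}(1+|x|^2)^{-\si}$ solve $w=G_0w^p$, and put $w_{\xi,\la}=\la^{-\si}w((\cdot-\xi)/\la)$. Let $Z_0$ and $Z_1,\dots,Z_n$ be the derivatives of $w_{\xi,\la}$ in $\la$ and $\xi$ at $(0,1)$. Set $f_a=pw^{p-1}Z_a$. Then $G_0f_a=Z_a$ and $|Z_a|\lesssim w$.

On the sphere, $\cL=I-pG_0w^{p-1}$ acts on harmonics of degree $j$ as $1-p(\si)_j/(s)_j$, which vanishes only for $j=1$. Hence $\cL$ is Fredholm on $L^{p+1}$. Its kernel is spanned by the $Z_a$, and its range is the annihilator of the $f_a$. We fix compactly supported smooth functions $\tilde f_a$ with $\det\ip{\tilde f_a}{Z_b}\ne0$.

Given $(k,\fr)$ on $\{|z|\le2R\}$, its \emph{norm at scale $R$} is the norm $\|\cdot\|_*$ of $(\chi_Rk,\chi_R\fr)$ after dilating $R$ to $1$. When this is less than $\eta$, let $G^R$ be the corresponding kernel and put $D_R=G^R-G^{R/2}$.

\begin{lemma}\label{lem-dy}
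We have $|D_R|\lesssim R^{-2\si}$ on $B_{R/4}\times B_{R/4}$. If $R\ge1$ and $|f|,|f'|\lesssim w^p$, then
\begin{equation}\label{eq-dy}
|D_Rf(x)|\lesssim(R+|x|)^{-2\si},\qquad \|D_Rf\|\lesssim R^{-\si},\qquad |\ip{f'}{D_Rf}|\lesssim R^{-2\si}.
\end{equation}
These bounds also hold for the difference of any two kernels whose metrics are models at scale $R$ and agree on $\{|z|\le R/2\}$. In addition, \eqref{eq-dy} holds for $G^R-G_0$ when $R\approx1$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop-G} and scaling, $|D_R(x,y)|\lesssim(R+|x|)^{-2\si}$ whenever $|y|\le R/8$. For other $y$, use $|D_R|\lesssim G_0$ and $w^p\lesssim(R+|y|)^{-2s}$.
\end{proof}

The operator $D_R$ is holomorphic in $(k,\fr)$ and vanishes at $0$. By Cauchy's estimates, its Taylor terms and remainders of order $j$ obey the same bounds, multiplied by the $j$-th power of the norm at scale $R$.

We also use the following observation. The term linear in $h$ of an $O(n)$-invariant quantity depends only on the $O(n)$-average of $h$. For trace-free $h$ this average is determined by $x\cdot h(x)x$. In conformal normal coordinates it therefore has norm $O(R^\delta)$ at scale $R$.

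\begin{lemma}\label{lem-mass}
Assume {\rm(G)} and $x_0\in\cZ$, and form $G^{r_0}$ from \eqref{eq-FG} in conformal normal coordinates at $x_0$. Then the mass exists and
\[\fm(x_0)=(G-G^{r_0})(0,0)+O(r_0^{2\varepsilon_0}).\]
If $G=G_g$ for a model metric $g$ written in these coordinates, then also
\begin{equation}\label{eq-massen}
\fm(x_0)\Big(\int w^p\Big)^2=\lim_{\la\to0}\la^{-2\si}\ip{w_{0,\la}^p}{(G-G_0)w_{0,\la}^p}.
\end{equation}
\end{lemma}
\begin{proof}
At scale $R$, the norm of $h$ is $O(R^{d+1})$. The norms of its average and of $\fr$ are $O(R^\delta)$. So the mean of $D_R(\cdot,0)$ over $|x|=\vr\le R/4$ is
\[O\big(R^{-2\si}(R^{2d+2}+R^\delta)\big)=O(R^{2\varepsilon_0}).\]
The same holds for $G^R-G_0$ when $R\approx4\vr$. Sum over dyadic $R\le r_0$, then let $\vr\to0$ and $r_0\to0$. For \eqref{eq-massen}, argue in the same way with the last bound in \eqref{eq-dy}.
\end{proof}

\section{Reduction process}\label{sec-red}
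\subsection{The quadratic energy}
For smooth trace-free $h$ on $S^n$, write
\[G_{g[\tau h]}=G_0+\tau T_1[h]+\tau^2T_2[h]+O(\tau^3).\]
The linear functional $h\mapsto\ip{w^p}{T_1[h]w^p}$ is invariant under the rotations of $S^n$, while no nonzero trace-free tensor is. So it vanishes. By M\"obius invariance the same is true for every bubble, and therefore
\begin{equation}\label{eq-crit}
\ip{f_a}{T_1[h]w^p}=0 .
\end{equation}
Thus there is a unique $\phi=\phi[h]$ with $\cL\phi=T_1[h]w^p$ and $\ip{\tilde f_a}\phi=0$ for all $a$. Define
\begin{align*}
\cQ(h)&=\ip{w^p}{T_2w^p}+p\ip{w^{p-1}\phi}{T_1w^p},\\
B_a(h)&=\ip{f_a}{T_2w^p}+p\ip{w^{p-1}\phi}{T_1f_a}+\frac{p(p-1)}2\int w^{p-2}Z_a\phi^2 .
\end{align*}
We write $\cQ(\cdot,\cdot)$ for the polarization of $\cQ$, and $\mathcal D=x\cdot\nabla$.

\begin{lemma}\label{lem-Q}
1. The form $\cQ$ is $O(n+1)$-invariant, and its radical contains the image of the conformal Killing operator. Moreover,
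\[\Pi(h):=B_0(h)=\cQ(h,\mathcal Dh),\qquad B_a(h)=\cQ(h,\pa_ah)\quad(a\ge1).\]

2. Let $h$ be a trace-free polynomial of degree less than $\si$, and let $|f|,|f'|\lesssim w^p$. As $R\to\infty$, the functions $T_1[\chi_Rh]f$ converge in $L^{p+1}$ and the numbers $\ip{f'}{T_2[\chi_Rh]f}$ converge. The limits are also those of the coefficients of $\tau$ and $\tau^2$ in the kernel $G^R$ of $(k[\tau h],0)$. With these limits as definitions, \eqref{eq-crit} and the formulas for $B_a$ remain true. Finally, $\cQ(h)$ is holomorphic in $\ga$ near $(0,\nu-\deg h)$, away from the integers.
\end{lemma}
\begin{proof}
1. The functional $\ip f{G_{g[h]}f}-\frac{2p}{p+1}\int|f|^{(p+1)/p}$ depends only on the conformal class and on the density $f$. It is invariant under diffeomorphisms, and $(h,f)=(0,w^p)$ is a critical point. Its quadratic part at this point is
\[\ip{w^p}{T_2w^p}+2\ip\psi{T_1w^p}+\ip\psi{G_0\psi}-\frac1p\int w^{1-p}\psi^2,\qquad \psi=f-w^p.\]
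The critical value in $\psi$ is attained at $\psi=pw^{p-1}\phi$ and equals $\cQ(h)$. This gives the invariance statements. Replacing $w$ by $w_{\xi,\la}$ changes the critical value to $\cQ(h(\xi+\la\,\cdot))$. We may differentiate it in $(\xi,\la)$ with $\psi$ held fixed, and the result is $2B_a$.

2. At scale $R\ge1$, the norm of $k[\tau h]$ is $O(|\tau|R^{\deg h})$. By \eqref{eq-dy}, the relevant coefficients of $D_R$ are $O(R^{\deg h-\si})$ and $O(R^{2\deg h-2\si})$, so they are summable over dyadic $R$. For $|\tau|\ll R^{-\deg h}$, the metric $g[\tau\chi_Rh]$ is a model at scale $R$. On $\{|z|\le R\}$ it differs from $(k[\tau h],0)$ only by a remainder, whose norm at scale $R'\le R$ is $O((R'/R)^\delta)$. Since $\delta>2\si$, the two kernels differ by $O(R^{-\si})$ and $O(R^{-2\si})$ in the last two senses of \eqref{eq-dy}. Cauchy's estimate in $\tau$ shows that their coefficients have the same limits. All of this is locally uniform in the bubble parameters and in complex $\ga$.

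Lastly, \eqref{eq-dy} gives $|T_1[h]w^p|\lesssim(1+|x|)^{\deg h}w$. So $w^{-1}T_1[h]w^p$ is a holomorphic function of $\ga$ with values in $L^2(S^n)$, where $\cL$ is an explicit multiplier.
\end{proof}

\subsection{The balancing condition}
Consider a sequence of kernels $G=G_0+T$ with $|T|\le C\eta G_0$ and $T\to0$ pointwise off the diagonal. Let $h$ be trace-free polynomials of degree less than $\si$, with norms $t=|h|\to0$, and let $\omega\to0$. Fix an index $a$ and assume that
\begin{align}
\|Tf-T_1[h]f\|&\le o(t)+C\omega\qquad\text{for }f=w^p,f_0,\dots,f_n,\label{eq-H1}\\
|\ip{f_a}{Tw^p}-\ip{f_a}{T_2[h]w^p}|&\le o(t^2)+C\omega(t+\omega).\label{eq-H2}
\end{align}

\begin{prop}\label{prop-bal}
Suppose that $u=w+\varphi$ solves $u=G(u_+^p+E)+\sum_bc_bZ_b$, with $\|\varphi\|\to0$. Put $e=\|E\|_{L^{(p+1)/p}}+\sum_b|\ip{\tilde f_b}\varphi|$. Then
\begin{equation}\label{eq-bal}
B_a(h)+\int Z_aE+\sum_bc_b\ip{f_a}{Z_b}=o(t^2)+O\big((\omega+e)(t+\omega+e)\big).
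\end{equation}
\end{prop}
\begin{proof}
With $N(\varphi)=u_+^p-w^p-pw^{p-1}\varphi$, the equation reads
\begin{equation}\label{eq-LS}
\cL\varphi-\sum c_bZ_b=Tw^p+pTw^{p-1}\varphi+G\big(N(\varphi)+E\big).
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, $\|GN(\varphi)\|\lesssim\|\varphi\|^{\min\{2,p\}}$. The operator $Tw^{p-1}$ tends to zero in norm on $L^{p+1}$. To see this, approximate $w^{p-1}$ in $L^{n/2\ga}$ by a compactly supported function and use dominated convergence. The map
\[(\varphi,c)\mapsto\Big(\cL\varphi-\sum c_bZ_b,\ \ip{\tilde f_b}\varphi\Big)\]
is invertible. Hence \eqref{eq-H1} gives $\|\varphi-\phi[h]\|\le o(t)+C(\omega+e)$.

Pairing \eqref{eq-LS} with $f_a$ yields
\[-\sum c_b\ip{f_a}{Z_b}=\ip{f_a}{Tw^p}+p\ip{Tf_a}{w^{p-1}\varphi}+\ip{Z_a+Tf_a}{N(\varphi)+E}.\]
Since $|Z_a|\lesssim w$, we have $\int Z_aN(\varphi)=\frac{p(p-1)}2\int w^{p-2}Z_a\varphi^2+o(\|\varphi\|^2)$. Also $\|Tf_a\|\lesssim t+\omega$. Inserting \eqref{eq-H1} and \eqref{eq-H2} gives \eqref{eq-bal}.
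\end{proof}

\section{Energy expansion}\label{sec-exp}
Let $\fJ_i$ be the space of symmetric trace-free matrices $h$ that are homogeneous polynomials of degree $i$ and satisfy $h(x)x=0$. Put $\fJ=\bigoplus_{2\le i<\si}\fJ_i$. The harmonic, divergence-free elements of $\fJ_\ell$ form the irreducible representation of $O(n)$ whose Young diagram has rows $(\ell,2)$.

\begin{prop}\label{prop-alg}
Let $0\ne H\in\fJ_\ell$ be harmonic and divergence-free, with $\ell\in\{2,3\}$. On the tensors $q(|x|^2)H$ of degree less than $\si$, the form $\Pi$ is equivalent to $\fB_\ell$, and $\Pi(H)$ is a positive multiple of $\mu_\ell$. If $\fB_2$ and $\fB_3$ are positive definite, then $\Pi$ is positive definite on all of $\fJ$.
\end{prop}

We may assume $\si>2$, so that $n\ge5$. Put $y_j=j(j+n-1)$. Then $y_j+y_{j+1}=2\zeta_j+n$ and $y_jy_{j+1}=\zeta_j(\zeta_j+n-1)$, so
\[q^\sharp(\zeta_j)=q(y_j)q(y_{j+1}).\]

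\subsection{The Hessian for $\ga<1$}
The TT tensors on $S^n$ split into inequivalent irreducible spaces $\mathcal H_j$, $j\ge2$, with diagram $(j,2)$. On $\mathcal H_j$ we have $\nabla^*\nabla+2=y_j$. By York's decomposition, Lemma \ref{lem-Q} and Schur's lemma,
\begin{equation}\label{eq-mj}
\cQ(h)=\sum_{j\ge2}m_j\|h_j\|_{L^2(S^n)}^2 ,
\end{equation}
where $h_j$ is the component of $h$ in $\mathcal H_j$.

Let $U=\rho^\si w+\cdots$ be the solution of $\Delta_{g_0}U+\si sU=0$ with boundary value $w$. It is a function of $r=\sd(o,\cdot)$. Put $d_\ga=2^{2\ga-1}\Gamma(\ga)/\Gamma(1-\ga)$. Let $\Psi=O(e^{-2\si r})$ be the radial solution of
\begin{equation}\label{eq-Psi}
n(n+1-\Delta_{g_0})\Psi=\frac{d_\ga}4\Big(\si sU^2-\frac{n-1}4\Delta_{g_0}U^2\Big).
\end{equation}

\begin{lemma}\label{lem-scalar}
Let $\ga<1$. If $\psi$ is the $g_0$-harmonic extension of an $L^2$-normalized spherical harmonic of degree $j\ge2$, then $m_j=\int\Psi|\nabla\psi|^2dv_{g_0}$. In particular $m_j=O(j^{2\ga})$, and \eqref{eq-mj} holds for polynomials of degree less than $\si$.
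\end{lemma}
\begin{proof}
Let $\psi_j(r)$ be the radial factor of $\psi$, and let $h\in\mathcal H_j$ have norm one. In polar coordinates about $o$, the tensor $k_1=\psi_j(r)h$ is a TT solution of the linearized Einstein equation. So we may choose the gauge in which $g[\tau h]=g_0\exp(\tau k_1+\tau^2k_2+\cdots)$, with $k_2=O(e^{-2r})$.

The metric $g_0e^{\tau k_1}$ has the same volume form as $g_0$ and the same Laplacian on radial functions. Hence $T_1[h]w^p=0$, and only $k_2$ contributes to $\cQ(h)$. Differentiating formula \eqref{eq-defP} in the direction $k_2$ gives
\[\cQ(h)=-d_\ga\int\ip\Theta{k_2}\,dv_{g_0},\qquad \Theta=-dU\otimes dU+\tfrac12\big(|\nabla U|^2-\si sU^2\big)g_0 .\]
The boundary terms here and below are $O(e^{(2\ga-2)r})$ and vanish in the limit.

Let $\dot R$ be the linearized scalar curvature at $g_0$. Its adjoint is $\dot R^*\Psi=\nabla^2\Psi-(\Delta\Psi)g_0+n\Psi g_0$. The tensor $d_\ga\Theta+4\dot R^*\Psi$ is spherically symmetric and divergence-free, and it is trace-free by \eqref{eq-Psi}. Its radial component is therefore a multiple of $\sinh^{-n-1}r$. Smoothness at $o$ forces the tensor to vanish. Thus
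\[\cQ(h)=4\int\Psi\,\dot R(k_2)\,dv_{g_0}.\]

The scalar curvature of $g[\tau h]$ is constant. So $\dot R(k_2)$ cancels the coefficient of $\tau^2$ in the scalar curvature of $dr^2+\sinh^2\!r\,g_{S^n}e^{\tau\psi_jh}$. By the second variation of total scalar curvature on $S^n$, the integral of that coefficient over $S^n$ is $-\frac14(\psi_j'^2+y_j\psi_j^2/\sinh^2r)$. This proves the formula for $m_j$.

The growth of $m_j$ follows from $\Psi=O(e^{-2\si r})$ and the usual $H^\ga$ estimate for harmonic extensions. For a polynomial $h$ of degree less than $\si$, we have $\chi_Rh\to h$ in $H^\ga(S^n)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-alg}}
\step1{The action of $\mathcal D$}
Under $O(n)$, the space $\mathcal H_j$ contains each type $(\ell,2-f)$ with $2\le\ell\le j$ and $0\le f\le2$ exactly once. Fix a type and a unit vector in it, and let $e_j\in\mathcal H_j$, $j\ge\ell$, be the corresponding orthonormal tensors. The operator $\mathcal D$ preserves the image of the conformal Killing operator. Modulo that image,
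\begin{equation}\label{eq-D}
\mathcal De_j=ja_je_{j+1}-(j+n-1)a_{j-1}e_{j-1},\qquad
a_j^2=\frac{(j-\ell+1)(j+\ell+n-1)}{(2j+n-1)(2j+n+1)}\cdot\frac{(j+f)(j+n-f)}{j(j+n)} .
\end{equation}

To see this, let $\vartheta$ be the polar angle, with $|x|=\tan(\vartheta/2)$. For $f=0$ the tensors are $\varphi(\vartheta)|x|^{-\ell}H$, with $H\in\fJ_\ell$ harmonic and divergence-free. The operators $\nabla^*\nabla+2$ and $\mathcal D$ act on $\varphi$ exactly as $-\Delta_{S^n}$ and $\mathcal D$ do for scalar functions of angular degree $\ell$. So \eqref{eq-D} follows from $2\mathcal D=[-\Delta_{S^n},\cos\vartheta]-n\cos\vartheta$ and the Gegenbauer recurrence.

In general, $\mathcal D$ is a component of a vector operator for $O(n+1)$, and by parity it maps $\mathcal H_j$ to $\mathcal H_{j-1}\oplus\mathcal H_{j+1}$. By the Wigner--Eckart theorem and the Gelfand--Tsetlin formulas \cite[Chapter 18]{VK}, its matrix elements between $\mathcal H_j$ and $\mathcal H_{j+1}$ depend on the $O(n)$-type only through the factor
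\[\big[(j-\ell+1)(j+\ell+n-1)(j+f)(j+n-f)\big]^{1/2}.\]
This gives \eqref{eq-D} for all $f$.

\step2{Polynomial tensors}
An element of $\fJ_i$ whose linearized Weyl tensor vanishes is zero \cite{Br0,FG}. Hence the TT projection is injective on $\fJ_i$, so only the types $(\ell,2-f)$ occur in $\fJ_i$. It also follows that $\fJ_i$ embeds in the space of Weyl tensors, of type $(2,2)$, with polynomial coefficients of degree $i-2$. Each linear factor adds or removes one box, so the type $(\ell,2-f)$ can occur only if $i=\ell+f+2b$ with $b\ge0$ an integer.

The coefficients $c_j$ of a homogeneous tensor of degree $i$ solve
\[ic_j=(j-1)a_{j-1}c_{j-1}-(j+n)a_jc_{j+1},\]
and so they are determined by $c_\ell$. Put
\[A_j=\frac{(j+\ell+n-1)(j+f)}{2j+n-1},\qquad C_j=\frac{(j-\ell)(j+n-1-f)}{2j+n-1},\]
and define $c^0_j$ by $c^0_\ell=1$ and $-(j+n)a_jc^0_{j+1}=A_jc^0_j$. For $c_j=c_j^0q(y_j)$, the right-hand side of the recurrence equals
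\[c_j^0\big(A_jq(y_{j+1})-C_jq(y_{j-1})\big).\]
We have $A_j-C_j=\ell+f$ and $A_{1-n-j}=-C_j$. Hence the bracket is again a polynomial in $y_j$, and its leading coefficient is that of $q$ multiplied by $\ell+f+2\deg q$. So degree $\ell+f+2b$ corresponds to a polynomial $q$ of degree exactly $b$.

By Schur's lemma it now suffices to evaluate $\Pi$ on tensors $h$ of a single type, with $c_j=c_j^0q(y_j)$ and $\ell+f+2\deg q<\si$.

\step3{The functional $\Lambda$}
Let $\ga<1$. By \eqref{eq-mj}, \eqref{eq-D} and summation by parts,
\[\Pi(h)=\sum_jb_j\,\hat w_j\,q^\sharp(\zeta_j),\qquad b_j=\frac{m_j}j-\frac{m_{j+1}}{j+n},\qquad \hat w_j=jA_j(c_j^0)^2 .\]
The boundary term is $O(j^{2\deg h-2\si})$ and tends to zero. From the definition of $c_j^0$,
\[\frac{\hat w_{j+1}}{\hat w_j}=\frac{(j+1)(j+\ell+n)(j+f+1)}{(j+n)(j-\ell+1)(j+n-f)}.\]
Therefore $\hat w_j$ is a positive multiple, independent of $\ga$, of $w_jN_{\ell,f}(\zeta_j)$, where
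\[w_j=\frac{\Gamma(j+1)^2\,\Gamma(j+n+2)}{\Gamma(j+n)^2\,\Gamma(j-1)},\qquad N_{\ell,f}(\zeta)=N_\ell(\zeta)\prod_{i=1}^f(\zeta-\zeta_{-i}).\]
Put $\tilde\Lambda(P)=\sum_{j\ge2}b_jw_jP(\zeta_j)$.

To identify $\tilde\Lambda$, take a harmonic, divergence-free $H\in\fJ_L$ and a harmonic polynomial $Y$ of degree $L$, both of norm one in $L^2(S^{n-1})$. They have the same coefficients $c_j$. The lowest one is a ratio of beta integrals:
\[c_L^2=\frac{\big(\int_{-1}^1(1-u)^L(1-u^2)^{\nu-1}du\big)^2}{\int_{-1}^1(1-u^2)^{L+\nu-1}du}=2^{n-1}\Gamma(\nu)^2\,\frac{\Gamma(2L+n)}{\Gamma(L+n)^2}.\]
Here $A_L=L$, and $w_LN_L(\zeta_L)=(L!)^2\Gamma(2L+n)/\Gamma(L+n)^2$. It follows that
\[\Pi(H)=2^{n-1}\Gamma(\nu)^2\,\tilde\Lambda(N_L)/((L-1)!)^2.\]
On the other hand, $Y$ is its own harmonic extension, so Lemma \ref{lem-scalar} gives $\Pi(H)=L\int\Psi|\nabla Y|^2dv_{g_0}$. By Appendix \ref{app-B}, we obtain $\tilde\Lambda=C(\ga)\Lambda$, where $C(\ga)$ extends holomorphically and is positive on $(0,\nu-1)$. Thus
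\begin{equation}\label{eq-key}
\Pi(h)=C(\ga)\,C_{\ell,f}\,\Lambda\big(N_{\ell,f}\,q^\sharp\big),\qquad C_{\ell,f}>0\text{ independent of }\ga .
\end{equation}
The polynomial $q$ attached to $h$ does not depend on $\ga$. By Lemma \ref{lem-Q} and analytic continuation around the integers, \eqref{eq-key} holds whenever $\deg h<\si$. The case $f=0$ proves the first assertion of the proposition.

\step4{Reduction to two forms}
We have $(\zeta-\zeta_{-i})N_L=N_{L+1}+(\zeta_L-\zeta_{-i})N_L$, and $\zeta_L>\zeta_{-i}$ for $i=1,2$. So $N_{\ell,f}$ is a positive combination of $N_\ell,\dots,N_{\ell+f}$. Next,
\[(y-y_{L+1})^\sharp=(\zeta-\zeta_L)(\zeta-\zeta_{L+1}),\qquad\text{whence}\qquad N_{L+2}\,q^\sharp=N_L\big((y-y_{L+1})q\big)^\sharp .\]
By induction, $\Lambda(N_Lq^\sharp)$ with $L+2\deg q<\si$ and $q\neq0$ is the value of $\fB_2$ or $\fB_3$ at a nonzero polynomial of admissible degree. Together with \eqref{eq-key}, this proves the second assertion.\qed

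\begin{lemma}\label{lem-pos}
The numbers $\mu_2$ and $\mu_3$ are positive whenever they are defined.
\end{lemma}
\begin{proof}
For $\ga<1$, all terms in \eqref{eq-mu} are positive. For $\ga>1$, use $\ga<\nu-2$ and $c\le\nu$. The modulus of the term $i=2$ is then at most $4/5$ of the term $i=1$. The term $i=3$ is negative only if $1<\ga<2$. In that case $\nu>4$ and $(\ga^2-1)(4-\ga^2)\le9/4$, so its modulus is less than $1/10$ of the term $i=1$.
\end{proof}

\section{Blow-up analysis and proof of Theorem \ref{thm-cpt}}\label{sec-cpt}
By (G), we have $u_i=Gu_i^p$. The kernel satisfies $G\approx\mathrm{dist}^{-2\si}$ and $|\nabla^jG|\lesssim\mathrm{dist}^{-2\si-j}$. Suppose that the maximum points converge to $x_0$, and fix a smooth family of conformal normal coordinates with centers near $x_0$. We drop the index $i$ and pass to subsequences freely.

\step1{The highest bubble}
Rescale $u$ at a maximum point to have height one. The rescaled functions are bounded, and they are equicontinuous by the kernel bounds. A limit satisfies $v=G_0v^p+v_\infty$ with a constant $v_\infty\ge0$. Since $v\ge v_\infty$ and the integral converges, $v_\infty=0$. By \cite{CLO,Li}, $v$ is a bubble.

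Since $\det\ip{\tilde f_a}{Z_b}\neq0$, a degree argument lets us adjust the center of the coordinates and the scale $\la\to0$ so that the following holds. The function $\la^\si u(\la\,\cdot)$, again called $u$, converges locally uniformly to $w$, and $\ip{\tilde f_a}{u-w}=0$ for all $a$. We work in these rescaled coordinates. Note that $u$ is bounded on the whole manifold, uniformly in $i$.

Let $\vr^*$ be the largest radius, at most a fixed small multiple of $1/\la$, such that $u\le2w$ on $B_{\vr^*}$. Then $\vr^*\to\infty$. There are two cases.
\begin{itemize}
\item[(A)] If $\la\vr^*\to0$, fix a small $r_0$ and put $\vr=\vr^*$.
\item[(B)] If $\liminf\la\vr^*>0$, take any $r_0$ small compared with this limit and put $\vr=r_0/(2\la)$.
\end{itemize}
Let $\hat G=G^{R_0}$ be the model kernel at scale $R_0=r_0/\la$. Put $\hat u=\hat G(u^p1_{B_\vr})$. On $B_\vr$ we have $u=\hat u+H'+H''$, where
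\[H'=(G-\hat G)(u^p1_{B_\vr}),\qquad H''=G(u^p1_{M\setminus B_\vr})\ge0 .\]
By Proposition \ref{prop-G}, $H'=O(\la^{2\si})$ on $B_\vr$, and locally uniformly
\begin{equation}\label{eq-Hp}
\la^{-2\si}H'\to(G-G^{r_0})(0,0)\int w^p,
\end{equation}
with the right-hand side taken in the unscaled coordinates at $x_0$. By the kernel bounds, $H''\approx H''(0)$ on $B_{\vr/2}$, and $H''/H''(0)\to1$ locally uniformly. Since $H''\le u\le2w$, it follows that $H''\lesssim\vr^{-2\si}$ on $B_\vr$.

\step2{The balancing condition}
Let $h\in\fJ$ consist of the Taylor terms of degree less than $\si$ of the rescaled metric, and put $t=|h|$. At scale $R\in[1,R_0]$:
\begin{itemize}
\item[-] $h$ has norm $a_R\lesssim\min\{tR^d,(\la R)^2\}$, with $a_R=t=0$ if $\si<2$;
\item[-] the rest of the boundary metric has norm $b_R\lesssim(\la R)^{d+1}$;
\item[-] $\fr$ and the $O(n)$-average of the boundary perturbation have norm $O((\la R)^\delta)$.
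\end{itemize}
Put $\omega=r_0^{\varepsilon_0}\la^\si$ and $T=\hat G-G_0$. Write $T$ as a sum of the $D_R$ over dyadic $R\le R_0$, together with $G^R-G_0$ at the initial scale $R\approx1$, and expand each term by Lemma \ref{lem-dy}. The error in \eqref{eq-H1} is bounded by
\[\sum_{R\le R_0}R^{-\si}\big(a_R^2+b_R+(\la R)^\delta\big)+\sum_{R>R_0}tR^{d-\si}\le o(t)+C\omega .\]
Since $w^p$ and $f_0$ are radial, the linear term in $\ip{f_0}{D_Rw^p}$ sees only the $O(n)$-average. So the error in \eqref{eq-H2} for $a=0$ is bounded by
\[\sum_{R\le R_0}R^{-2\si}\big(a_R^3+a_Rb_R+b_R^2+(\la R)^\delta\big)+\sum_{R>R_0}t^2R^{2d-2\si}\le o(t^2)+C\omega(t+\omega).\]
The constant $C$ does not depend on $r_0$. Also $T\to0$ pointwise off the diagonal, because $a_R+b_R\to0$ for each fixed $R$.

Now $\hat u=\hat G(\hat u^p+E)$ with $E=u^p1_{B_\vr}-\hat u^p$. We have $0\le\hat u\lesssim w$, and $\|\hat u-w\|\to0$ by dominated convergence. Moreover $|E|\lesssim w^{p-1}\vr^{-2\si}$ on $B_\vr$, and $|E|\lesssim w^p$ outside. It follows that $e=o(\vr^{-\si})$. Since $\int f_0=\si\int w^p$, we also get
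\[\int Z_0E=\si\big(H'(0)+H''(0)\big)\int w^p+o(\vr^{-2\si}).\]
By Proposition \ref{prop-alg}, $\Pi(h)\ge2c_1t^2$ for some $c_1>0$. Proposition \ref{prop-bal} and Young's inequality therefore give
\begin{equation}\label{eq-poh}
c_1t^2+\si\big(H'(0)+H''(0)\big)\int w^p\le Cr_0^{2\varepsilon_0}\la^{2\si}+o(\vr^{-2\si}).
\end{equation}

\step3{Case {\rm(A)} does not occur}
Here $\la^{2\si}=o(\vr^{-2\si})$, so \eqref{eq-poh} gives $H''(0)=o(\vr^{-2\si})$. Hence $\int_{B_{4\vr}\setminus B_\vr}u^p=o(1)$.

By maximality of $\vr$, there is $x_*$ with $|x_*|=\vr$ and $u(x_*)=2w(x_*)$. Let $\Omega=B(x_*,\vr/2)$. Then $\int_\Omega u^p=o(1)$. Since $u$ is bounded and $2\si p>n$, H\"older's inequality yields
\begin{equation}\label{eq-kato}
\sup_x\int_\Omega|x-y|^{-2\si}u^{p-1}(y)\,dy=o(1).
\end{equation}
For $x\in\Omega$, let $\delta_x$ be the distance from $x$ to $\pa\Omega$. Since $\int_{B_{4\vr}}u^p=O(1)$, the equation gives
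\[u(x)\lesssim\delta_x^{-2\si}+\int_{B(x,\delta_x/2)}|x-y|^{-2\si}u^p(y)\,dy .\]
By \eqref{eq-kato}, the number $K=\sup_\Omega\delta_x^{2\si}u$ satisfies $K\lesssim1+o(1)K$. So $u\lesssim\vr^{-2\si}$ on $B(x_*,\vr/4)$.

Split the integral $H''(x_*)$ into the parts over this ball, over the rest of $B_{4\vr}\setminus B_\vr$, and over $M\setminus B_{4\vr}$. Each is $o(\vr^{-2\si})$; for the first, use \eqref{eq-kato} again. Finally, $\hat G\le(1+C\eta)G_0$, $u\le2w$ on $B_\vr$ and $u\to w$ locally. These imply $\hat u(x_*)\le(1+C\eta+o(1))w(x_*)$. Thus $u(x_*)<2w(x_*)$, a contradiction.

\step4{Conclusion}
In case (B), divide \eqref{eq-poh} by $\la^{2\si}$ and use $H''\ge0$ and \eqref{eq-Hp}. This gives
\[c_1\limsup\la^{-2\si}t^2+\si\Big(\int w^p\Big)^2(G-G^{r_0})(0,0)\le Cr_0^{2\varepsilon_0}.\]
So $t=O(\la^\si)$. The unscaled Taylor coefficient of degree $j<\si$ is then $O(\la^{\si-j})$, and therefore $x_0\in\cZ$. Letting $r_0\to0$ and using Lemma \ref{lem-mass}, we obtain $\fm(x_0)\le0$.

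If $\fm>0$ on $\cZ$, the solutions are thus uniformly bounded. The equation $u=Gu^p$ gives $\max u\ge C^{-1}$ and a uniform H\"older bound. Hence $\min u\ge C^{-1}\int u^p\ge C^{-1}$. Elliptic regularity then gives bounds in every $C^j(M)$.\qed

\section{Search for a balanced metric and proof of Theorem \ref{thm-non}}\label{sec-non}
Suppose that $\fB_\ell$ takes a negative value. By Lemma \ref{lem-pos} this requires $\deg q\ge1$. So $\si>\ell+2$ and $n>2(\ell+2)$.

Let $W\neq0$ be an algebraic Weyl tensor on $\R^4$. Put $H'_{ij}=W_{ikjm}x^kx^m$, multiplied by $x_5$ if $\ell=3$. Let $H''$ be a copy of $H'$ on a disjoint set of coordinates, and put $H=H'+H''$. For each $a\in\{1,\dots,n\}$, let $H^a$ be one of $H',H''$ that does not involve the $a$-th coordinate. Then $H$ has type $(\ell,2)$ and $x_aH^a$ has type $(\ell+1,2)$.

\step1{A nondegenerate balanced polynomial}
For $h=q(|x|^2)H$ and $K\in\fJ_{\ell+1}$ of type $(\ell+1,2)$, Schur's lemma gives
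\[\cQ(K,\pa_ah)+\cQ(h,\pa_aK)=\beta(h)\int_{S^{n-1}}x_a\ip HK ,\]
where $\beta$ is linear in $h$. Take $h=H$ and $K=x_aH^a$. The first term vanishes, because the type $(\ell+1,2)$ does not occur in degree $\ell-1$. The second equals $\cQ(H^a)=\Pi(H^a)/\ell>0$. So $\beta(H)\ne0$.

By Proposition \ref{prop-alg}, there is a plane of tensors $q(|x|^2)H$ that contains $H$ and on which $\Pi$ is indefinite. Its two null lines span it, so one of them contains an $h_*$ with $\beta(h_*)\ne0$. Moreover $\Pi(h_*,H)\neq0$. For $\theta\in\R^{n+1}$ put
\[h_\theta=h_*+\theta_0H+\sum_{a=1}^n\theta_ax_aH^a,\qquad F(\theta)=\big(B_a(h_\theta)\big)_{a=0}^n .\]
By parity under $x\mapsto-x$, we have $F(0)=0$, and $F'(0)$ is block diagonal. Its blocks are $2\Pi(h_*,H)$ and $\beta(h_*)\int_{S^{n-1}}x_ax_b|H^b|^2$. The latter is diagonal with nonzero entries. Hence $F'(0)$ is invertible. Fix a small closed ball $\mathcal A$ about $0$ that $\theta\mapsto\theta-F'(0)^{-1}F(\theta)$ maps into its interior.

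\step2{A background of positive mass}
Let $h^\flat=\varphi(|x|)H$, where $\varphi\ne0$ is smooth and supported in $(1,2)$. Let $\fm_2$ be the coefficient of $\tau^2$ in the mass of $g[\tau h^\flat]$ at $0$. The coefficient of $\tau$ vanishes by averaging. By \eqref{eq-massen} and the proof of Lemma \ref{lem-mass}, $\fm_2$ is holomorphic in $\ga$.

For $\ga<1$, all dilates of $h^\flat$ are TT on the sphere, so their corrections $\phi$ vanish. Thus, by \eqref{eq-massen},
\[\fm_2\Big(\int w^p\Big)^2=\lim_{\la\to0}\la^{-2\si}\cQ\big(h^\flat(\la\,\cdot)\big).\]
We compute this limit by Lemma \ref{lem-scalar}, after an inversion. Then $\la^{-\si}U$ tends to $c_{n,\ga}\rho^\si$. By \eqref{eq-Psi}, $\la^{-2\si}\Psi$ tends to
\[\frac{d_\ga c_{n,\ga}^2\,\si\big(s+(n-1)\ga\big)}{4n(n+1+4\si\ga)}\,\rho^{2\si}.\]
Let $\psi$ be the harmonic extension of the inverted scalar profile $f\in C_c^\infty(\R^n)$ of $h^\flat$. Its Fourier transform in $x$ is a multiple of $(\rho|\xi|)^\nu K_\nu(\rho|\xi|)\hat f$. By \eqref{eq-bessel},
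\[\int\rho^{2\si}|\nabla\psi|^2dv_{g_0}=C_n\|f\|_{\dot H^\ga}^2\int_0^\infty v^{2\si+1}(K_\nu^2+K_{\nu-1}^2)\,dv=C_n'\|f\|^2_{\dot H^\ga}\frac{\Gamma(1-\ga)\Gamma(\si+1)\Gamma(\si+\nu)}{\Gamma(\si+1/2)}.\]
The factor $\Gamma(1-\ga)$ cancels against $d_\ga$. By analytic continuation, $\fm_2>0$ for every $\ga$ under consideration. Fix $\tau>0$ small, so that $g[\tau h^\flat]$ has positive mass at $0$.

\step3{The family of metrics}
Let $x_i=(2^{-i},0,\dots,0)$ and $r_i=2^{-i-3}$. Fix $d'\in(d,\si)$ and put $t_i=\la_i^{d'}$. For $\boldsymbol\theta=(\theta_i)_{i\ge i_0}$ with $\theta_i\in\mathcal A$, define
\[h^{\boldsymbol\theta}=\tau h^\flat+\sum_{i\ge i_0}\chi\Big(\frac{x-x_i}{r_i}\Big)\,t_i\,h_{\theta_i}\Big(\frac{x-x_i}{\la_i}\Big).\]
The supports are disjoint. Choose $\la_i\to0$ so fast that the $i$-th term has $C^i$ norm at most $2^{-i}$ and $(\la_i/r_i)^\si=o(t_i)$. This is possible because $d<d'<\si$.

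Then $h^{\boldsymbol\theta}$ is smooth and vanishes to infinite order at $0$, so $0\in\cZ$. For $i_0$ large, $g[h^{\boldsymbol\theta}]$ exists and satisfies (G). Its mass at $0$ is positive: the error in Lemma \ref{lem-mass} is uniform, so the mass is close to that of $g[\tau h^\flat]$.

\step4{Choice of the parameters}
Rescale at $x_i$ by $\la_i$. At scales $R\le r_i/(2\la_i)$, the boundary perturbation is exactly $h=t_ih_{\theta_i}$, and $\fr$ has norm $O((\la_iR)^\delta)$. The larger scales contribute $O((\la_i/r_i)^\si)$ and $O((\la_i/r_i)^{2\si})$, by \eqref{eq-dy}. The sum over all scales of the linear terms in $\ip{f_a}{D_Rw^p}$ vanishes by \eqref{eq-crit}, and its tail is $O(t_i(\la_i/r_i)^{2\si-d})$. So the sums in Step 2 of Section \ref{sec-cpt} give \eqref{eq-H1} and \eqref{eq-H2} for every $a$, with $\omega=(\la_i/r_i)^\si=o(t_i)$. These estimates are uniform in $\boldsymbol\theta$ and $i_0$.

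Apply the contraction principle to \eqref{eq-LS} with $E=0$ and $\ip{\tilde f_b}\varphi=0$. It gives $u_i=w+\varphi_i$, with $\|\varphi_i\|\lesssim t_i$, and multipliers $c_{i,b}$. Both depend continuously on $\boldsymbol\theta$ in the product topology. By Proposition \ref{prop-bal},
\[F_i(\boldsymbol\theta):=-t_i^{-2}\Big(\sum_bc_{i,b}\ip{f_a}{Z_b}\Big)_{a=0}^n=F(\theta_i)+o(1)\qquad\text{as }i\to\infty,\]
uniformly in $\boldsymbol\theta$. For $i_0$ large, the map $\boldsymbol\theta\mapsto\big(\theta_i-F'(0)^{-1}F_i(\boldsymbol\theta)\big)_i$ therefore sends the compact convex set $\prod_i\mathcal A$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point.

For this single metric all the multipliers vanish. Undoing the rescalings, we have $u_i=G(u_i)_+^p$ for every $i\ge i_0$. Since $G>0$, each $u_i$ is positive. The regularity theorem for critical integral equations \cite{Li} and elliptic regularity show that $u_i$ is smooth. The $L^{p+1}$ norm of $u_i$ concentrates at $0$, so $\max u_i\to\infty$. By the same regularity theorem, $u_i$ stays bounded away from $0$, where its $L^{p+1}$ norm is small. Hence the maximum points converge to $0$.\qed

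\section{Large dimensions and proof of Theorem \ref{thm-large}}\label{sec-large}
\step1{The limiting forms}
Fix $L$ and put $\alpha=\ga/\nu$. Uniformly in $\ga$, the sum in \eqref{eq-mu} is asymptotic to
\[\binom{\nu-1}{L-1}\nu\sum_{i=1}^L\binom{L-1}{i-1}\frac{(-\alpha^2)^{i-1}}{2i+1}\Big(\frac{1-\alpha^2}2+\frac1{2i-1}\Big)=\binom{\nu-1}{L-1}\frac\nu2\int_0^1(1-\alpha^2u^2)^Ldu .\]
Hence
\begin{equation}\label{eq-ratio}
\frac{\mu_{L+1}}{n\mu_L}=\frac{(L+1)^2}{2(1+\alpha)(\si-L-1)}\cdot\frac{\int_0^1(1-\alpha^2u^2)^{L+1}du}{\int_0^1(1-\alpha^2u^2)^Ldu}\,\big(1+O(n^{-1})\big).
\end{equation}
Substitute $\zeta=\zeta_\ell+nJ$ and $y=y_\ell+nJ$. As $n\to\infty$, the polynomial $N_{\ell+i}/(n^iN_\ell)$ tends to $J^{\underline i}$, and $q^\sharp$ tends to $q(J)q(J+1)$. So $\fB_\ell/\mu_\ell$ approaches the form $q\mapsto\Lambda_\ell(q(J)q(J+1))$, where $\Lambda_\ell(J^{\underline i})=M_i:=\mu_{\ell+i}/(n^i\mu_\ell)$.

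In the basis $J^{\underline i}$, $0\le i\le3$, eliminating the constant polynomial leaves the symmetric matrix with entries
\begin{align*}
S_{11}&=M_2+M_1-M_1^2-\tfrac14,\\
S_{12}&=M_3+3M_2+\tfrac12M_1-M_1M_2-M_1^2,\\
S_{22}&=M_4+6M_3+6M_2-(M_1+M_2)^2,\\
S_{13}&=M_4+\tfrac92M_3+\tfrac94M_2-M_1M_3-\tfrac32M_1M_2,\\
S_{23}&=M_5+\tfrac{17}2M_4+15M_3+3M_2-(M_3+\tfrac32M_2)(M_1+M_2),\\
S_{33}&=M_6+12M_5+36M_4+24M_3-(M_3+\tfrac32M_2)^2 .
\end{align*}
Let $\Delta_2=S_{11}$, $\Delta_3$ and $\Delta_4$ be its leading minors. The minor $\Delta_j$ is relevant when $\si>\ell+2j-2$.

By \eqref{eq-ratio}, $M_1$ and $M_2$ are $O(1/\si)$ uniformly in $n$. So $\Delta_2<0$ once $\si$ and $n$ exceed fixed constants. For bounded $\si$ we have $\alpha\to1$, and in the limit
\[M_0=1,\qquad\frac{M_{i+1}}{M_i}=\frac{(\ell+i+1)^3}{(4\ell+4i+6)(\si-\ell-i-1)}.\]
The functions $(\si-\ell-2j+2)\Delta_j$ are rational in $\si$ and $1/n$. They converge in $C^1$ on bounded intervals, up to the endpoint $\si=\ell+2j-2$. It therefore suffices to study the limit.

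\step2{The form $\fB_3$}
For $5<\si\le8.2$ we have $M_1>0.8$ and $M_2\ge2M_1^2$. Hence $S_{11}\ge\frac12M_2+\frac23M_1>0$.

For $7<\si\le8.2$, put $v=M_3/M_2$. Then
\[M_1\le1.2,\qquad M_2\le3.4,\qquad M_2\le3M_1,\qquad v\ge3.7,\qquad M_4\ge2.5\,vM_3.\]
These bounds give $S_{11}\ge0.72M_2$, $\;0<S_{12}\le M_3+2.2M_2$ and $S_{22}\ge M_4+5M_3$. Therefore
\[\Delta_3/M_3^2\ge0.72\,(2.5+5/v)-(1+2.2/v)^2>0.2 .\]
So $\fB_3$ is positive definite for $\si\le8.2$ and large $n$.

\step3{The form $\fB_2$}
With $u=\si-3$ and $x=\si-6$, direct expansion gives
\[\Delta_2=\frac{-49u^3+427u^2+237u+729}{196\,u^2(u-1)},\qquad
\Delta_3=\frac{4032\,P(x)}{196^2\cdot1573\,u^3(u-1)^3(u-2)^2(u-3)},\]
where
\begin{multline*}
P(x)=196020000+254178420x+119569812x^2+1088353x^3\\-23562022x^4-10616859x^5-2032030x^6-154154x^7 .
\end{multline*}
Thus $\Delta_2>0$ for $4<\si\le8.2$. By Descartes' rule, $P$ has exactly one positive root, and $P(2.1)>0>P(2.2)$. Let $\si_3\in(8.1,8.2)$ be the corresponding value of $\si$. Then $\Delta_3>0$ on $(6,\si_3)$, and $\Delta_3<0$ for all $\si>\si_3$.

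It remains to study $\Delta_4$ on $(8,\si_3]$. Sylvester's identity gives
\[S_{11}\Delta_4=\Delta_3K_1-K_2^2,\qquad K_1=S_{11}S_{33}-S_{13}^2,\qquad K_2=S_{11}S_{23}-S_{12}S_{13}.\]
We have $P(2)=324849440$ and $P'(2)=-1317026272$, and $P$ is concave for $x\ge2$. Together with the denominator of $\Delta_3$, this gives $(\log\Delta_3)'<-6$ on $(8,\si_3)$.

Inserting the values of the $M_i$, one checks two facts on $[8,8.2]$. First, $(\si-8)K_1$ is positive and decreasing, from about $153$ to about $104$. Second, the polynomial $u^4(u-1)^3(u-2)^2(u-3)(u-4)K_2$ is positive and increasing. Hence $(\log K_1)'<-5$ and $(\log K_2)'>-4$.

It follows that $\Delta_3K_1/K_2^2$ decreases from $+\infty$ to $0$ on $(8,\si_3)$, with negative derivative. So $\Delta_4$ has exactly one zero $\si_*$ in $(8,\si_3]$. This zero is simple, and $\Delta_4$ is positive before it and negative after it. Evaluation at $\si=8.1$ and $\si=8.11$ shows that $8.1<\si_*<8.11$.

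By the $C^1$ convergence, for large $n$ the corresponding minor has a unique zero $\si_n\to\si_*$. Both forms are positive definite for $\si<\si_n$. For each $\si>\si_n$, one of the minors $\Delta_2,\Delta_3,\Delta_4$ of $\fB_2$ is negative. The theorem follows with $\ga_n^*=\nu-\si_n$ and $a_*=2\si_*$.\qed

\appendix
\section{The Green's function}\label{app-A}
We prove Proposition \ref{prop-G}. The argument combines the formal construction of \cite{GZ} with almost diagonal matrices, as in \cite{FJ}. We work on the round sphere, and $\rho$ now denotes the defining function $2\rho/(1+|z|^2)$. Fix $\nu<s''<s'<s$. For complex $\ga$, exponents in estimates are replaced by their real parts. We use the standard convolution bound on hyperbolic space,
\begin{equation}\label{eq-conv}
\int e^{-s'\sd(z,z'')}e^{-s''\sd(z'',z')}\,dv(z'')\lesssim e^{-s''\sd(z,z')} .
\end{equation}
For equal exponents it holds with an extra factor $1+\sd(z,z')$.

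Let $L_g=-\Delta_g-\si s$. By \cite[Theorem C]{Le} and homogeneity, $L_{g_0}$ is an isomorphism from $C^{2,1/2}$ to $C^{0,1/2}$ with the weight $e^{-s'\sd(z,\cdot)}$, uniformly in $z$. By a Neumann series the same holds for $L_g$, and the inverse is holomorphic in $(k,\fr,\ga)$.

\step1{The operator}
Because $k$ is even and $\ga$ is not an integer, every smooth $f$ has a formal extension $\rho^\si(f+\rho^2f_1+\dots+\rho^{2n}f_n)$. Here $f_j$ is a differential operator of order $2j$ applied to $f$. Let $V_f$ agree with this extension up to $O(\rho^{s+\varepsilon})$, for some $\varepsilon>0$. Since $\delta>2\ga$, we have $E_f:=L_gV_f=O(\rho^{s+\varepsilon})$. Define
\begin{equation}\label{eq-defP}
\ip{P_gf}{f'}=d_\ga\int E_f\,\big(V_{f'}-L_g^{-1}E_{f'}\big)\,dv_g .
\end{equation}
By Green's formula this does not depend on the choice of extensions. It is symmetric. Indeed, the boundary term of $\int(E_fV_{f'}-V_fE_{f'})$ has a limit, and up to $o(1)$ it consists of the non-constant powers $\rho^{2j-2\ga}$, so the limit is zero.

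If $g$ is Poincar\'e--Einstein, the coefficient of $\rho^s$ in $-L_g^{-1}E_f$ is the scattering matrix applied to $f$. This uses that our coordinates differ from geodesic ones by an even change of variables and by terms of relative order $\rho^\delta$. Green's formula then shows that $P_g=P^\ga$. The same formula \eqref{eq-defP} holds on any manifold satisfying (G), where $L_g$ is invertible with the weight $\rho^{s'}$ by \cite[Theorem C]{Le}.

\step2{Atoms}
An \emph{atom} at $z=(x,\ell)$, with $\ell\le1/100$, is a smooth function $f$ supported in $B(x,\ell)$ such that $|\nabla^jf|\lesssim\ell^{-\si-j}$ for $j\le l$. Cutting off its formal extension at $\rho=\ell$, we may assume that $V_f$ and $E_f$ are supported in $B(x,\ell)\times(0,\ell)$, with
\[|V_f|\lesssim(\rho/\ell)^\si,\qquad |E_f|\lesssim(\rho/\ell)^{s+\varepsilon}.\]
The second bound also holds in $C^{0,1/2}$. Hence $|L_g^{-1}E_f|\lesssim e^{-s'\sd(z,\cdot)}$.

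Let $f'$ be an atom at $z'$, with $\ell'\le\ell$. The integral of $E_fV_{f'}$ is $O((\ell'/\ell)^{s+\varepsilon})$, and it vanishes unless the supports meet. On the support of $E_{f'}$ we have $e^{-\sd(z,\cdot)}\lesssim e^{-\sd(z,z')}\rho/\ell'$. By \eqref{eq-defP}, symmetry and Schwarz's lemma,
\begin{equation}\label{eq-atom}
|\ip{P_gf}{f'}|\lesssim e^{-s'\sd(z,z')},\qquad |\ip{(P_g-P_{g_0})f}{f'}|\lesssim\|g\|_*\,e^{-s'\sd(z,z')} .
\end{equation}

\step3{Inversion}
For a radial bump function $a\ge0$, homogeneity gives
\[|x-y|^{-2\si}=C\int_0^\infty\!\!\int_{\R^n}\ell^{-2\si}\,a\Big(\frac{x-\xi}\ell\Big)\,a\Big(\frac{y-\xi}\ell\Big)\,\frac{d\xi\,d\ell}{\ell^{n+1}} .\]
Use this for small $\ell$ in two stereographic charts, with a partition of unity. What remains is a smooth kernel, which we localize and expand in Fourier series. We obtain
\[G_0(x,y)=\int a_\varsigma(x)\,b_\varsigma(y)\,d\mu(\varsigma),\]
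where $a_\varsigma$ and $b_\varsigma$ are atoms at points $z_\varsigma$, and $\mu$ gives bounded mass to hyperbolic unit balls. Applied to a smooth function, this integral converges in $C^\infty$.

Put
\[\varpi_y(z)=\sum_{j\ge0}2^{j\si}e^{-s''\sd(z,(y,2^{-j}))}.\]
Then $|b_\varsigma(y)|\lesssim\varpi_y(z_\varsigma)$. By \eqref{eq-conv} and \eqref{eq-atom}, the equation
\[c_y(\varsigma)=b_\varsigma(y)-\int\ip{(P_g-P_{g_0})a_{\varsigma'}}{b_\varsigma}\,c_y(\varsigma')\,d\mu(\varsigma')\]
has a solution, given by a Neumann series, with $|c_y(\varsigma)-b_\varsigma(y)|\lesssim\|g\|_*\varpi_y(z_\varsigma)$. Define
\[G_g(x,y)=\int c_y(\varsigma)\,a_\varsigma(x)\,d\mu(\varsigma).\]
Since $G_0P_{g_0}f=f$, the equation for $c_y$ gives $\int c_y(\varsigma)\ip{P_ga_\varsigma}f\,d\mu=f(y)$ for every smooth $f$.

Because $s''>\si$, summing geometric series gives $\int\varpi_x\varpi_y\,dv\lesssim|x-y|^{-2\si}$. This proves the bound on $G_g-G_0$. It also allows us to test two such superpositions of atoms against each other, which shows that $G_g$ is symmetric and unique, and hence equivariant. If $g$ is Poincar\'e--Einstein, $G_g$ is a positive kernel inverting the self-adjoint operator $P^\ga$. Part 1 follows.

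\step4{Localization}
Write $P,L,G$ and $P',L',G'$ for the objects attached to $g$ and $g'$. If $g'$ is a general manifold, then $G'$ is a pseudodifferential kernel of order $-2\ga$. A dyadic partition of unity then writes $G'(x,\cdot)$ as a superposition of atoms that obeys the same estimates as in Step 3. Call an atom \emph{inner} if its center lies in $B_{3/4}$, and \emph{outer} otherwise.

Let $f$ be inner, and let $\tilde\chi$ be supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\le0.9\}$. Then $V_f$ and $E_f$ are the same for both metrics, and
\[L'^{-1}E_f=\tilde\chi L^{-1}E_f-L'^{-1}[L,\tilde\chi]L^{-1}E_f=\tilde\chi L^{-1}E_f+O(\ell^{s'}\rho^{s'}).\]
By \eqref{eq-defP}, if $f'$ has its center in $B_{0.85}$, then
\[\ip{(P-P')f}{f'}=O\big((\ell\ell')^{s'}\big).\]
For any other atom $f'$, both $\ip{Pf}{f'}$ and $\ip{P'f}{f'}$ are $O((\ell\ell')^{s'})$.

Let $x\neq y$ lie in $B_{1/2}$. Let $G_y^{\rm in}$ and $G_x'^{\,\rm in}$ be the inner parts of $G_y=G(\cdot,y)$ and $G'_x=G'(x,\cdot)$. Outer atoms vanish on $B_{1/2}$, so
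\[G(x,y)-G'(x,y)=\ip{G_y^{\rm in}}{P'G'_x}-\ip{PG_y}{G_x'^{\,\rm in}} .\]
The pairs of inner atoms contribute at most $C\int\varpi_x\rho^{s'}dv\int\varpi_y\rho^{s'}dv$. On outer atoms, $\varpi_x$ and $\varpi_y$ are $O(\rho^{s''})$. By \eqref{eq-conv} and \eqref{eq-atom}, the mixed pairs therefore contribute at most $C\int(\varpi_x+\varpi_y)\rho^{s''}dv$. Each of these integrals is bounded by
\[C\sum_j(1+j)\,2^{-j(s''-\si)}<\infty.\]
For a difference in $y$ at two points $y,y'$, the $j$-th term of the weight gains the factor $\min\{1,2^j|y-y'|\}$, and likewise in $x$. This gives the H\"older bound and completes the proof.\qed

\section{The values of the moments}\label{app-B}
Let $\ga<1$, and let $Y$ be a harmonic polynomial of degree $L<\si$, with norm one in $L^2(S^{n-1})$. We show that
\begin{equation}\label{eq-goal}
L\int\Psi|\nabla Y|^2dv_{g_0}=C(\ga)\,\frac{\mu_L}{((L-1)!)^2},
\end{equation}
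where $C(\ga)$ does not depend on $L$, extends holomorphically, and is positive on $(0,\nu-1)$.

\step1{The spherical transform}
Put $\kappa=u(\nu-u)$, so that $-\frac14\Delta_{g_0}\rho^{2u}=\kappa\rho^{2u}$. Write $\kappa_i=i(\nu-i)$ and $\Gamma_a(\kappa)=\Gamma(u+a)\Gamma(\nu-u+a)$. As in \cite{GQ,KMW}, the Fourier transform of $U$ in $x$ is
\[\frac{C_nc_{n,\ga}}{\Gamma(\ga)\Gamma(\si)}\,\rho^\nu K_\ga(|\xi|)K_\ga(\rho|\xi|).\]
We also have the classical integral
\begin{equation}\label{eq-bessel}
I_a(u):=\int_0^\infty v^{2u-1}K_a(v)^2dv=\frac{\sqrt\pi\,\Gamma(u)\Gamma(u+a)\Gamma(u-a)}{4\,\Gamma(u+1/2)} .
\end{equation}
By Plancherel's theorem, $\int U^2\rho^{2u}dv_{g_0}$ is a multiple of $I_\ga(u)I_\ga(\nu-u)$. Since $n+1+4\kappa=4(u+\frac12)(\nu-u+\frac12)$, equation \eqref{eq-Psi} gives, for $\ga<\operatorname{Re}u<\si$,
\[\hat\Psi(\kappa):=\int\Psi\rho^{2u}dv_{g_0}=\frac{C_nc_{n,\ga}^2}{\Gamma(1-\ga)\Gamma(\ga)\Gamma(\si)^2}\;\Gamma_{-\ga}\Gamma_\ga\cdot(\kappa+c)\frac{\Gamma_0}{\Gamma_{3/2}} .\]
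At $\kappa=\kappa_1$ the factor $\Gamma(1-\ga)$ cancels. So $\hat\Psi(\kappa_1)/(\kappa_1+c)$ extends holomorphically in $\ga$ and is positive on $(0,\nu-1)$.

\step2{Divided differences}
The $O(n)$-average of $|\nabla Y|_{g_0}^2$ is $C_nL(L+\nu-1)\rho^2|x|^{2L-2}$. On the functions $E_i=\rho^{2i}|x|^{2(L-i)}$, $1\le i\le L$, we have
\[-\tfrac14\Delta_{g_0}E_i=\kappa_iE_i-(L-i)(L-i+\nu-1)E_{i+1}.\]
Among them, only $E_L$ is nonzero at $o$. By the mean value property,
\[\int\Psi E_1\,dv_{g_0}=\big(\hat\Psi(-\tfrac14\Delta_{g_0})E_1\big)(o)=(L-1)!\,(\nu)_{L-1}(-1)^{L-1}\hat\Psi[\kappa_1,\dots,\kappa_L],\]
where the bracket denotes a divided difference. So the left-hand side of \eqref{eq-goal} equals
\begin{equation}\label{eq-dd}
C_nL^2(L-1)!\,(\nu)_L\,(-1)^{L-1}\hat\Psi[\kappa_1,\dots,\kappa_L].
\end{equation}

\step3{Summation}
Suppose that a function $\beta$ satisfies
\[\frac{\beta(\kappa_{i+1})}{\beta(\kappa_i)}=\frac{(i+a)(i+b)}{(\nu-i-1+a)(\nu-i-1+b)}.\]
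Then
\[(-1)^m\beta[\kappa_i,\dots,\kappa_{i+m}]=\frac{\beta(\kappa_i)\,(\nu-1+a+b)^{\underline m}}{m!\,(\nu-i-1+a)^{\underline m}\,(\nu-i-1+b)^{\underline m}} .\]
This follows by induction on $m$ from $\kappa_{i+m+1}-\kappa_i=(m+1)(\nu-2i-m-1)$ and
\[(\nu-i-1-m+a)(\nu-i-1-m+b)-(i+a)(i+b)=(\nu-2i-m-1)(\nu-1-m+a+b).\]
Coincident nodes are covered by continuity in $\nu$.

Take $(a,b)=(-\ga,\ga)$ and normalize $\beta=\Gamma_{-\ga}\Gamma_\ga$ to equal $1$ at $\kappa_1$. This gives
\[(-1)^{L-i}\beta[\kappa_i,\dots,\kappa_L]=\binom{\nu-1}{L-i}\frac{\prod_{m=1}^{i-1}(m^2-\ga^2)}{\prod_{m=2}^L((\nu-m)^2-\ga^2)} .\]
Next take $(a,b)=(0,-\nu-\frac12)$ and normalize $\tilde\beta=\Gamma_0/\Gamma_{3/2}$ in the same way. Leibniz's rule for the factor $\kappa+c$ gives
\[(-1)^{i-1}\big((\kappa+c)\tilde\beta\big)[\kappa_1,\dots,\kappa_i]=\frac{3\big(c+\frac{\nu-i}{2i-1}\big)}{(2i+1)\,(i-1)!\,(\nu-2)^{\underline{i-1}}} .\]
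Apply Leibniz's rule once more, to the product $(\kappa+c)\tilde\beta\cdot\beta$, and insert the result in \eqref{eq-dd}. This is \eqref{eq-goal}, with $\mu_L$ given by \eqref{eq-mu}.\qed

\end{document}
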